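# Persistence of mass-action systems by minimizing one linear function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pantea proved that bounded trajectories of a variable-rate mass-action system are persistent if the stoichiometric subspace is two-dimensional and the stoichiometric subnetworks are lower-endotactic. He also proved the Global Attractor Conjecture in dimension three. We give a short, self-contained proof of both theorems that works in every dimension and constructs no invariant region. If a trajectory approached the boundary, an elementary lemma about compact sets would give a linear function whose minimum along an initial piece of the trajectory is attained at a positive time at which the function is strictly increasing.

## 1. Introduction

### 1.1 The theorems

A *network* is a finite set $\mathcal R$ of reactions $y\to y'$ between *complexes* $y,y'\in\mathbb Z^n_{\ge0}$. Its *stoichiometric subspace* $S$ is the span of the vectors $y'-y$. Fix $0<\eta<1$. A *positive solution* is a locally absolutely continuous function $x:[0,T)\to\mathbb R^n_{>0}$, with $0<T\le\infty$, such that for almost every $t$

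$$
\dot x=\sum_{y\to y'\in\mathcal R}\kappa_{y\to y'}(t)\,x^y\,(y'-y),
\qquad \eta\le\kappa_{y\to y'}(t)\le 1/\eta. \tag{1}
$$

Here $x^y=\prod_i x_i^{y_i}$. Such a system is called *$\kappa$-variable*. Integrating (1) shows that $x$ stays in its *class* $(x(0)+S)\cap\mathbb R^n_{>0}$. A solution on $[0,\infty)$ is *persistent* if $\liminf_{t\to\infty}x_i(t)>0$ for all $i$.

For $w\in\mathbb R^n$, call a reaction *$w$-essential* if $w\cdot(y'-y)\ne0$. The network *passes the test for $w$* if, among the $w$-essential reactions, all those with the least value of $w\cdot y$ satisfy $w\cdot(y'-y)>0$. This holds vacuously if no reaction is $w$-essential. Following [CNP, P], the network is *endotactic* if it passes the test for all $w\in\mathbb R^n$, and *lower-endotactic* if it passes for all $w\in\mathbb R^n_{\ge0}$.

**Theorem 1.** *Let $x$ be a positive solution of (1). Suppose that the network is lower-endotactic and $x$ is bounded, or that the network is endotactic. Then $x$ stays in a compact subset of $\mathbb R^n_{>0}$.*

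This gives the two main theorems of [P] without their restrictions on the dimension. The remaining terms are defined in Section 4.

**Theorem A** ([P, Theorem 5.1] when $\dim S=2$). *In a $\kappa$-variable mass-action system whose stoichiometric subnetworks are lower-endotactic in Pantea's sense, every bounded trajectory with positive initial condition is persistent.*

**Theorem B** ([P, Theorem 6.3] when $\dim S=3$). *In a complex-balanced mass-action system, every trajectory with positive initial condition converges to the unique positive equilibrium in its class.*

### 1.2 Previous work

Craciun, Nazarov and Pantea [CNP] proved Theorem 1 for two species by constructing invariant polygons. Pantea [P] proved Theorem A for $\dim S=2$. He projects onto pairs of coordinates, analyzes the curves on which two rates balance by Newton polygons and Puiseux series, builds a polygon in each projection, and intersects the resulting cylinders. His proof of Theorem B also uses earlier theorems on the vertices and facets of a class.

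In arbitrary dimension, Anderson [A] proved Theorem B for networks with one linkage class. Gopalkrishnan, Miller and Shiu [GMS] proved permanence for strongly endotactic networks. Craciun [C] proposed a general proof of Theorem B by constructing zero-separating hypersurfaces for toric differential inclusions.

In September 2026, OpenAI [O] proved boundedness and persistence for weakly reversible mass-action systems in all dimensions, with an accompanying Lean formalization. This implies Theorem B, and it is the simplest earlier approach in general dimension that I know of.

The geometric core of that approach is an affine approximation lemma. A layered construction produces a finite family of affine functions with scale-dependent constant terms. At every point of a large box, each function that is active in the envelope of the family must have its slope close to the normalized logarithm of the point. The permitted error is prescribed in advance and may depend discontinuously on the slope. Peng, Deng, Zou and Li [PDZL1] adapt this lemma to stochastic networks. My description relies on their account, as I have not had access to the text of [O].

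### 1.3 What is new

The contribution is the proof, and specifically Lemma 2. The constructions in [CNP, P, C, O] must find suitable normal vectors throughout a region and make them fit together. We start from a hypothetical bad trajectory and find **one** vector that works along **one** sequence of its points. Each coordinate of this vector is the least number with a stated property.

There is therefore no family of affine functions, no choice of constant terms or tolerances, no gluing, and no invariance theorem. The proof of Theorem 1, given in full in Sections 2 and 3, uses only subsequences and the rearrangement inequality. It handles variable rates and networks that are not weakly reversible, as Theorem A requires. I make no priority claim for the dimension-free statements themselves.

Two ideas are borrowed. The first is to use a linear function where its slope matches the logarithmic position. This is the idea behind the affine approximation lemma of [O], and Lemma 2 is a one-point substitute for that lemma. The second is to compare monomials along a sequence, as in [A, GMS]. The two computations in Lemma 3 are of this standard kind, and they appear for weakly reversible networks in [PDZL2, Proposition 3.1].

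## 2. A lemma about compact sets

For positive sequences $u_m$ and $h_m\to0$, the notation $u_m=h_m^{b+o(1)}$ means $\log u_m/\log h_m\to b$.

**Lemma 2.** *Let $K_1,K_2,\dots$ be nonempty compact subsets of $\mathbb R^n_{>0}$. Let $h_m$ be the largest number with $K_m\subset[h_m,1/h_m]^n$, and suppose that $h_m\to0$. Then there are a vector $w\neq0$ and, along a subsequence, points $p^{(m)}\in K_m$ such that*

$$
w\cdot p^{(m)}=\min_{q\in K_m}w\cdot q
\qquad\text{and}\qquad
p^{(m)}_i=h_m^{\,w_i+o(1)}\quad(1\le i\le n).
$$

The idea is to sort the coordinates and raise all the weights together, starting from $-1$. We continue as long as the remaining increase of the minimum is negligible compared with $h^r$, where $r$ is the current weight. We then freeze the weight of the largest coordinate and go on raising the others.

*Proof.* We suppress the index $m$. Sets, points and minima depend on $m$, while the numbers $w_i,a,b,r,\varepsilon$ do not. Call a nonnegative sequence *$r$-small* if it is $O(h^{r+\varepsilon})$ for some $\varepsilon>0$.

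Let $q^\downarrow$ be $q$ with its coordinates sorted in nonincreasing order. The set $Z=\{q^\downarrow:q\in K\}$ is compact. We choose $-1=w_0\le w_1\le\dots\le w_n\le1$ in turn, passing to a subsequence at each step, so that the functions

$$
L_k(z)=\sum_{i\le k}w_iz_i+w_k\sum_{i>k}z_i
$$

have the following property.

> $(P_k)$ For every sequence of points $z\in Z$ such that $L_k(z)-\min_Z L_k$ is $w_k$-small, we have $z_i=h^{w_i+o(1)}$ for $1\le i\le k$.

Property $(P_0)$ is vacuous. Each $(P_k)$ passes to subsequences, since the missing terms of a sequence $z$ can be filled in with minimizers of $L_k$.

**Choice of $w_k$.** Assume $(P_{k-1})$ and put $a=w_{k-1}$. For $a\le r\le2$ define

$$
s(z)=z_k+\dots+z_n,\qquad \ell_r(z)=\sum_{i<k}w_iz_i+r\,s(z),
$$

$$
f(r)=\min_Z\ell_r,\qquad D(r)=f(2)-f(r).
$$

Then $\ell_a=L_{k-1}$. Since $s\ge h$ on $Z$, the function $D$ is nonnegative and nonincreasing, and $D(1)\ge h$. In particular, $D(1)$ is not $1$-small. Let

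$$
b=\inf\{r\in[a,1]: D(r)\text{ is not }r\text{-small}\}.
$$

The infimum is attained. Indeed, if $D(b)=O(h^{b+\varepsilon})$, then by monotonicity $D(r)$ would be $r$-small whenever $b\le r<b+\varepsilon$, contrary to the definition of $b$.

Set $w_k=b$, so that $L_k=\ell_b$. For each $j\ge1$ we have $D(b)\ge h^{b+1/j}$ for infinitely many $m$. We may therefore pass to a subsequence on which $D(b)\ge h^{b+o(1)}$. For $a\le r<b$, the sequence $D(r)$ remains $r$-small.

**Proof of $(P_k)$.** Suppose that $E=\ell_b(z)-f(b)$ is $b$-small. From

$$
f(2)\le\ell_2(z)=f(b)+E+(2-b)s(z)
$$

we get $3s(z)\ge D(b)-E$. Since $z$ is sorted, $s(z)\le nz_k$. Hence

$$
z_k\ge h^{b+o(1)}.
$$

It remains to prove the reverse inequality, and to show that $(P_{k-1})$ applies to $z$.

If $b=a$, then $L_k=L_{k-1}$, so $(P_{k-1})$ applies. For $k>1$ it gives $z_k\le z_{k-1}=h^{b+o(1)}$. For $k=1$ we have $z_1\le h^{-1}=h^b$.

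If $b>a$, then for each $r\in[a,b)$,

$$
\big(\ell_r(z)-f(r)\big)+(b-r)\,s(z)\;=\;E+f(b)-f(r)\;\le\;E+D(r).
$$

The right side is $r$-small. The two terms on the left are nonnegative, so both are $r$-small. The first term, with $r=a$, shows that $(P_{k-1})$ applies. The second term, with $r$ arbitrarily close to $b$, gives $z_k\le s(z)\le h^{b+o(1)}$. This proves $(P_k)$.

**Conclusion.** Put $w=(w_1,\dots,w_n)$, so that $L_n(z)=w\cdot z$. If $w=0$, then every point of $Z$ minimizes $L_n$. But some point of $Z$ has a coordinate equal to $h$ or $1/h$, which contradicts $(P_n)$. So $w\ne0$.

Choose $p\in K$ such that $p^\downarrow$ minimizes $L_n$ on $Z$. Along a subsequence, one permutation sorts every $p$. Relabel the coordinates so that $p=p^\downarrow$; this does not change $Z$. By $(P_n)$, we have $p_i=h^{w_i+o(1)}$. Since $w$ is nondecreasing, the rearrangement inequality gives

$$
w\cdot q\ \ge\ w\cdot q^\downarrow\ \ge\ w\cdot p\qquad\text{for all }q\in K. \qquad\blacksquare
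$$

## 3. Proof of Theorem 1

For $w\in\mathbb R^n$ and $x\in\mathbb R^n_{>0}$, let

$$
g_w(x)=\min_{\kappa\in[\eta,1/\eta]^{\mathcal R}}\ \sum_{y\to y'}\kappa_{y\to y'}\,x^y\;w\cdot(y'-y).
$$

The minimum is attained by taking $\eta$ in the positive terms and $1/\eta$ in the negative ones, so $g_w$ is continuous. Every positive solution satisfies $w\cdot\dot x\ge g_w(x)$ almost everywhere.

**Lemma 3.** *Suppose that the network passes the test for $w\ne0$. Let $c\in\mathbb R^n_{>0}$, let $h_m\to0$, and let $p^{(m)}\in c+S$ satisfy $p_i^{(m)}=h_m^{w_i+o(1)}$ for all $i$. Then, for all large $m$,*

$$
w\cdot p^{(m)}<w\cdot c\qquad\text{and}\qquad g_w(p^{(m)})>0 .
$$

*Proof.* Again we suppress $m$. If $w_i>0$ then $p_i\to0$, and if $w_i<0$ then $p_i\to\infty$. So $w_i(p_i-c_i)$ is eventually negative whenever $w_i\ne0$. This proves the first inequality.

Since $p-c\in S$, it follows that some reaction is $w$-essential. Let $\mu$ be the least value of $w\cdot y$ among the $w$-essential reactions, and note that $p^y=h^{w\cdot y+o(1)}$. By the test, $g_w(p)$ has a positive term of size $h^{\mu+o(1)}$, and every negative term has $w\cdot y>\mu$. The finitely many negative terms are thus $O(h^{\mu+\varepsilon})$ for some $\varepsilon>0$, and the positive term dominates. $\blacksquare$

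*Proof of Theorem 1.* Suppose that $x$ stays in no compact subset of $\mathbb R^n_{>0}$. Choose $T_m<T$ with $T_m\uparrow T$, and put $K_m=x([0,T_m])$. Then $h_m\to0$. Lemma 2 gives $w\ne0$ and, along a subsequence, times $t_m\in[0,T_m]$ with

$$
w\cdot x(t_m)=\min_{0\le t\le T_m}w\cdot x(t),\qquad x_i(t_m)=h_m^{w_i+o(1)} .
$$

If $x$ is bounded, the second relation forces $w\ge0$. So under either hypothesis the network passes the test for $w$.

Apply Lemma 3 with $c=x(0)$, and fix a large $m$. Then $t_m>0$ and $g_w(x(t_m))>0$. By continuity of $g_w$, the function $w\cdot x(t)$ is strictly increasing near $t_m$. It is therefore smaller just before $t_m$ than at $t_m$, a contradiction. $\blacksquare$

Theorem 1 allows $T<\infty$. It therefore also shows that these solutions cannot reach the boundary or blow up in finite time.

## 4. Pantea's two theorems

### Proof of Theorem A

We need only compare definitions. The *stoichiometric subnetworks* are obtained by grouping the complexes according to their cosets modulo $S$. They partition the reactions.

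For one such subnetwork, let $A$ be the affine hull of its complexes, $V$ the linear space parallel to $A$, and $C=A\cap\mathbb R^n_{\ge0}$. The polyhedron $C$ contains the complexes, so its affine hull is $A$. A vector $v\in V$ is *inward* if $y\mapsto v\cdot y$ attains its minimum over $C$ at a point of the relative boundary of $C$. Pantea calls the subnetwork lower-endotactic if it passes the test for every nonzero inward vector [P, Section 3].

Let $w\ge0$, and let $v$ be its orthogonal projection onto $V$. On $A$, the functions $w\cdot y$ and $v\cdot y$ differ by a constant. So for this subnetwork the tests for $w$ and $v$ coincide.

If $v=0$, the test is vacuous. If $v\ne0$, the linear function $w\cdot y$ is nonconstant and nonnegative on the polyhedron $C$. It therefore attains its minimum, and does so on the relative boundary. Thus $v$ is inward, and the subnetwork passes the test for $w$.

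A $w$-essential reaction with least $w\cdot y$ in the whole network also has least $w\cdot y$ among the $w$-essential reactions of its own subnetwork. Hence the whole network passes the test for every $w\ge0$, and Theorem 1 applies. $\blacksquare$

### Proof of Theorem B

This deduction is classical and uses the Lyapunov function of Horn and Jackson [HJ]. We include it for completeness.

Here the rates $\kappa_{y\to y'}$ are constant. The system is *complex-balanced* if, for some $c\in\mathbb R^n_{>0}$, the positive flows $J_{y\to y'}=\kappa_{y\to y'}c^y$ have equal inflow and outflow at every complex.

Fix a reaction $y\to y'$. No flow leaves the set of complexes reachable from $y'$, so no flow enters it. Hence this set contains $y$; that is, the network is *weakly reversible*.

Now suppose that $w\cdot y'<w\cdot y$, and follow a directed path from $y'$ to $y$. The first $w$-essential reaction on this path has its source at level $w\cdot y'$. So $w\cdot y$ is not least among the $w$-essential reactions. This shows that the network is endotactic. By Theorem 1, each trajectory with positive initial condition exists for all time and stays in a compact subset of $\mathbb R^n_{>0}$.

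Let $H(x)=\sum_i x_i(\log(x_i/c_i)-1)$, and put $u=\nabla H(x)=\log(x/c)$, taken coordinatewise. Convexity of the exponential and the balance of flows give

$$
\dot H=\sum_{y\to y'}J_{y\to y'}\,e^{u\cdot y}\,u\cdot(y'-y)
\ \le\ \sum_{y\to y'}J_{y\to y'}\big(e^{u\cdot y'}-e^{u\cdot y}\big)=0,
$$

with equality only if $u\perp S$.

LaSalle's invariance principle says that if a $C^1$ function is nonincreasing along an autonomous flow, then its derivative along the flow vanishes on the $\omega$-limit set of every precompact trajectory. So every $\omega$-limit point $q$ satisfies $\log(q/c)\perp S$. Two such points $q,q'$ in the same class satisfy $(q-q')\cdot(\log q-\log q')=0$, which forces $q=q'$. All trajectories in the class therefore converge to the same positive point, and this point is the only equilibrium in the class. $\blacksquare$

## 5. A by-product: permanence

Nothing above depends on this section. Lemma 2 concerns arbitrary compact sets, so it also applies to $\omega$-limit sets. This yields the statement of the Extended Permanence Conjecture of [CNP].

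**Corollary 4.** *Fix an endotactic network, a number $\eta$ and a class. There is a compact subset of the class in which every positive solution of (1) on $[0,\infty)$ in that class eventually stays.*

*Proof.* By Theorem 1, the $\omega$-limit set of each such solution is a nonempty compact subset of the class. It suffices to show that all these sets lie in one box $[\delta,1/\delta]^n$, since every solution then eventually stays in $[\delta/2,2/\delta]^n$.

If there is no such box, apply Lemmas 2 and 3 to a sequence of $\omega$-limit sets with $h_m\to0$. We obtain a vector $w$, a solution $x$ with $\omega$-limit set $K$, and a point $p\in K$ such that $w\cdot p=\min_{q\in K}w\cdot q$ and $g_w(p)>0$.

Choose $t_j\to\infty$ with $x(t_j)\to p$. Since $\dot x$ is bounded and $g_w$ is continuous, there is $\tau>0$ such that $g_w(x(t))\ge g_w(p)/2$ on $[t_j-\tau,t_j]$ for all large $j$. Any limit point $q$ of $x(t_j-\tau)$ then lies in $K$ and satisfies $w\cdot q\le w\cdot p-\tau g_w(p)/2$. This contradicts the choice of $p$. $\blacksquare$

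## References

[A] D. F. Anderson, *A proof of the Global Attractor Conjecture in the single linkage class case*, SIAM J. Appl. Math. 71 (2011), 1487–1508.

[C] G. Craciun, *Toric differential inclusions and a proof of the Global Attractor Conjecture*, arXiv:1501.02860 (2015; version 3, 2026).

[CNP] G. Craciun, F. Nazarov and C. Pantea, *Persistence and permanence of mass-action and power-law dynamical systems*, SIAM J. Appl. Math. 73 (2013), 305–329; arXiv:1010.3050.

[GMS] M. Gopalkrishnan, E. Miller and A. Shiu, *A geometric approach to the Global Attractor Conjecture*, SIAM J. Appl. Dyn. Syst. 13 (2014), 758–797.

[HJ] F. Horn and R. Jackson, *General mass action kinetics*, Arch. Rational Mech. Anal. 47 (1972), 81–116.

[O] OpenAI, *Boundedness and persistence of weakly reversible mass-action systems*, preprint, 25 September 2026, with Lean source, https://github.com/openai/math.

[P] C. Pantea, *On the persistence and global stability of mass-action systems*, SIAM J. Math. Anal. 44 (2012), 1636–1673; arXiv:1103.0603.

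[PDZL1] S. Peng, C. Deng, Y. Zou and R. Li, *Weakly reversible stochastic mass-action systems are positive recurrent*, arXiv:2611.36789 (2026).

[PDZL2] S. Peng, C. Deng, Y. Zou and R. Li, *Weakly reversible mass-action systems have no nontrivial absolute concentration robustness*, arXiv:2611.38052 (2026).
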